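\documentclass[oribibl]{llncs}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[ruled,vlined]{algorithm2e}

\newcommand{\mK}{{\cal K}}
\newcommand{\mO}{{\cal O}}
\newcommand{\mS}{{\cal S}}
\newcommand{\mB}{{\cal B}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\up}{\mathrm{up}}

\begin{document}

\title{\Large Maintaining Consecutive-Ones Matrices and Interval Graphs in Polylogarithmic Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Booth and Lueker's algorithm can add rows to a consecutive-ones matrix, but it cannot
remove or alter them. We give a deterministic data structure that decides whether
changing an entry preserves the consecutive-ones property and, if so, makes the change
and updates the column ordering. It takes $O(\log^3 N)$ worst-case time, where $N$ is
the number of rows and columns. Rows and columns can be inserted and deleted within the
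same bound per 1. The best previous bound for recognizing an $n$-vertex interval graph
under edge insertions and deletions was $O(n)$ per update. We reduce it to $O(\log^3 n)$.
\end{abstract}

\section{Introduction}

A binary matrix has the {\em consecutive-ones property} if its columns can be ordered so
that no row has a 0 between two 1's. An {\em interval model} of a graph assigns an
interval of the line to each vertex, so that two vertices are adjacent exactly when their
intervals meet. The graphs that have such a model are the {\em interval graphs}. By a
{\em clique} we mean a maximal set of pairwise adjacent vertices. The {\em clique matrix}
of a graph is the incidence matrix of its vertices (rows) and cliques (columns). It has the
consecutive-ones property if and only if the graph is an interval graph~\cite{FG65}.

For a fixed input, both classes are well understood. Booth and Lueker recognize them in
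linear time~\cite{BL76}. Their minimal obstructions were determined by Lekkerkerker andBoland~\cite{LB62} and by Tucker~\cite{Tuck72}, and Lindzey and McConnell find one in linear
time~\cite{LM16}. That algorithm relies on the ability of Booth and Lueker's PQ tree to
accept rows one at a time. A PQ tree offers no way to withdraw an arbitrary row or to correct
an entry, however. These operations are natural ones in the applications mentioned
in~\cite{LM16}: searching for a large consecutive-ones submatrix, and locating errors in data.

In the {\em fully dynamic recognition problem} for a class, we hold a member of the class
and receive a sequence of proposed updates. An update that would leave the class must be
refused. Any other update must be carried out, and the ordering or model must be brought up
to date. For proper interval graphs, Hell, Shamir and Sharan solved this problem in
$O(d+\log n)$ time for an update involving $d$ edges~\cite{HSS01}. For general interval
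graphs, Hsu handled vertex insertions alone in $O(m+n\log n)$ total time, where $m$ is the
number of edges~\cite{Hsu96}. Ibarra gave the first fully dynamic algorithm, with
$O(n\log n)$ time per edge update~\cite{Ibarra10}. Crespelle improved this to $O(n)$ per
edge or vertex update~\cite{Crespelle19}. To our knowledge, no $o(n)$ bound has been given
for the fully dynamic problem, and no polylogarithmic bound has been given for changing the
entries of a consecutive-ones matrix.

In this paper, we obtain the following bounds. They are deterministic and hold in the worst case.

\begin{itemize}
\item In a matrix with $N$ rows and columns in total, changing an entry takes $O(\log^3 N)$
time. Inserting or deleting a row or column with $k$ 1's takes $O((k+1)\log^3 N)$ time
(Theorem~\ref{thm:matrix}).
\item In an interval graph, inserting or deleting an edge takes $O(\log^3 n)$ time.
Inserting or deleting a vertex of degree $d$ takes $O((d+1)\log^3 n)$ time
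(Theorem~\ref{thm:graph}).
\end{itemize}
The space is $O(N)$ or $O(n)$ words, regardless of the number of 1's or edges. Edge updates
require $\Omega(\log n)$ time (Proposition~\ref{prop:lower}).

Such bounds cannot be had by maintaining the PQ tree node by node, since changing one entry
can create or destroy $\Omega(N)$ nodes. We store only one ordering of the columns, and alter
it by reversing intervals. The reversals are guided by a different tree, the {\em cluster
tree}, which is defined by counting the rows that two columns share. This tree can be read
off the ordering, it changes very little when an entry changes, and it contains enough of the
nodes of the PQ tree to tell us which reversals to try.

Holm and Rotenberg maintain a planar graph by keeping one embedding, aligned along the heavy
paths of a decomposition tree, and changing it by a few flips per update~\cite{HR20a,HR20b}. We
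borrow this strategy from them, and heavy paths from Sleator and Tarjan~\cite{ST83}. The
cluster tree is the classical single-linkage dendrogram of the columns. Its relation to PQ
trees has been used for static seriation problems; see~\cite{CCNP23}. What we add is that,
unlike the PQ tree, it is stable enough under updates to support this strategy. We also need a
fact about matrices that differ in one entry: if both have the consecutive-ones property but
no ordering serves both, then an ordering of either one becomes an ordering of the other when a
single column is moved (Lemma~\ref{lem:move}).

Three questions remain open. The first is the gap between $\log n$ and $\log^3 n$. The second
is whether similar bounds hold when updates that leave the class must be carried out rather
than refused. The third concerns certificates. When we refuse an update, the algorithms
of~\cite{LM16} can produce a Tucker submatrix or a Lekkerkerker-Boland subgraph in linear time.
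We do not show how to produce one in time nearly proportional to its own size.

\section{Preliminaries}

We identify a row with the set of columns where it has a 1. Different rows may be equal as
sets. Two sets {\em overlap} if they intersect and neither contains the other. An ordering of
the columns is {\em valid} if every row is consecutive in it. Throughout, $M$ is a matrix that
has a valid ordering. We disregard matrices with fewer than two columns, for which nothing
needs to be done.

Fix a valid ordering. An {\em interval} is a nonempty set of consecutive columns. There is a
{\em gap} between each two neighboring columns, and an {\em outer gap} at each end of the
ordering. An interval has two {\em bounding} gaps, and the gaps between its columns are its
{\em inner} gaps. A row {\em passes through} its inner gaps. An interval $X\subseteq Z$ is
{\em at an end} of the interval $Z$ if they share a bounding gap. Disjoint intervals that share
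a bounding gap are {\em adjacent}.

\begin{definition}
A nonempty set of columns is {\em solid} if it is an interval in every valid ordering. It is
{\em free} if no row overlaps it.
\end{definition}

Single columns, nonempty rows, and nonempty intersections of solid sets are solid. Reversing a
free interval of a valid ordering gives another valid ordering.

For a set $\mO$ of rows, the {\em $\mO$-components} are the components of the graph that joins
two columns when a row of $\mO$ contains both. If the rows of $\mO$ are consecutive in an
ordering, we get the $\mO$-components by cutting it at the gaps that no row of $\mO$ passes
through. In particular, they are solid.

A column $c$ is {\em dominated} if some other column belongs to every row that contains $c$. In
any valid ordering, one of the neighbors of $c$ is then such a column.

We use the PQ tree only in proofs. We identify each node with the set of leaves below it.

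\begin{theorem}[\cite{BL76}]
There is a rooted ordered tree whose leaves are the columns of $M$, and whose internal nodes
are {\em P nodes}, with at least two children, and {\em Q nodes}, with at least three, such that
the valid orderings are exactly the leaf orderings obtained by permuting the children of P nodes
and reversing the order of the children of Q nodes.
\end{theorem}

\begin{proposition}\label{prop:solid}
The solid sets are the nodes and the unions of consecutive children of Q nodes. No solid set
overlaps a node or a union of children of a P node. In particular, these latter sets are free.
\end{proposition}
\begin{proof}
The listed sets are clearly solid. Let $X$ be solid with $|X|>1$, and let $U$ be the lowest node
containing it. If $X$ overlapped a child of $U$, reversing that child would break up $X$. So $X$
is a union of at least two children of $U$. If $U$ is a P node, these are all of its children,
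since any other child could be placed between two of them. The remaining statements follow,
because nonempty rows are solid. \qed
\end{proof}

For a solid set $X$ other than the root, let $\up(X)$ be the lowest node that properly contains
$X$. If $\up(X)$ is a P node, $X$ is one of its children. If it is a Q node, $X$ is a union of
consecutive children, and of at least two of them if $X$ is not free.

\section{Representing a matrix, given a valid ordering}\label{sect:word}

We store the matrix as a sequence of {\em tokens}. Each column is a token, and the columns appear
in the current ordering. Each nonempty row has an {\em opening} and a {\em closing} token, which
are {\em mates}, and the columns between them are the columns of the row. We maintain this
invariant:
\begin{quote}
$(*)$ The tokens of two rows alternate only if the rows overlap.
\end{quote}
Thus, within a gap, the closing tokens precede the opening tokens, the closing tokens are sorted
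from smaller rows to larger, and the opening tokens are sorted from larger rows to smaller.

A {\em position} is a place between two tokens or at an end of the sequence. Its {\em height} is
the number of rows that open before it and close after it. A segment of the sequence is {\em
self-contained} if it contains the mate of each of its row tokens.

\begin{lemma}\label{lem:word}
The sequence can be stored in $O(N)$ space so that each of the following queries takes
$O(\log N)$ time:
\begin{itemize}
\item find the rank of a token among all tokens or among the columns, or select by rank;
\item find the minimum height in a range;
\item find the nearest position of height below $h$, on a given side of a given position;
\end{itemize}
and each of the following operations takes $O(\log^2 N)$ time:
\begin{itemize}
\item find the leftmost and rightmost mates of the tokens in a segment;
\item insert or delete a column token, or the two tokens of a row;
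\item reverse a self-contained segment, or move it to another position.
\end{itemize}
\end{lemma}
\begin{proof}
Put the tokens at the leaves of a balanced tree that has parent pointers and reversal flags, and
that supports splitting and joining in $O(\log N)$ worst-case time. Reversal exchanges opening and
closing tokens. Each tree node stores the number of tokens of each kind below it, and the minimum
relative height in each direction. The queries are then standard.

Each tree node also points to the two row tokens below it whose mates are leftmost and rightmost.
A segment is covered by $O(\log N)$ tree nodes, so its extreme mates are found with $O(\log N)$ rank
queries. An update creates or alters $O(\log N)$ tree nodes. Consider any other tree node. Inserting
or deleting tokens does not change the relative order of the mates of its tokens. If a self-contained
segment is reversed or moved, its tokens and their mates lie all inside the segment or all outside,
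so the order of the mates is either kept or reversed together with the flag. Its pointers therefore
remain correct. Once the tree has its new shape, we recompute the pointers of the altered nodes from
the bottom up, with $O(1)$ rank queries each. \qed
\end{proof}

\begin{lemma}\label{lem:free}
Given an interval $J$, it takes $O(\log^2 N)$ time to test whether $J$ is free and, if so, to reverse
it. Inserting tokens for a row equal to $J$ takes the same time. Both operations preserve $(*)$.
\end{lemma}
\begin{proof}
Take the segment from the first column of $J$ to the last. By binary search in the two bounding gaps,
extend it over the tokens of the rows properly contained in $J$. A row has both tokens in the resulting
segment if it is properly contained in $J$, one token if it overlaps $J$, and none otherwise. So $J$ is
free exactly when the segment is self-contained. Reversing the segment then changes no alternation. A new
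pair of tokens placed immediately around the segment alternates only with rows that overlap $J$. \qed
\end{proof}

\begin{definition}\label{def:edit}
An {\em edit} is one of the following changes, provided that the ordering is valid before and after it.
\begin{enumerate}
\item Change the entry in row $R$ and column $c$.
\item Insert a dominated column $c$, by inserting its token at a given position.
\item Delete a dominated column $c$, provided that rows that overlapped still overlap afterward, except
possibly for pairs that involve one known row $R$.
\end{enumerate}
The {\em edit gaps} are the two gaps next to $c$ or, in the third case, the gap that replaces them.
\end{definition}

An edit takes $O(\log^2 N)$ time and preserves $(*)$: in the first and third cases we remove the tokens
of $R$ and put them back by Lemma~\ref{lem:free}, and inserting a column destroys no overlap.

The proviso for deletion holds if some other column agrees with $c$ on all rows other than $R$, apart
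from rows of size one. It also holds if, in some valid ordering, no row begins or ends at $c$. Indeed, a
row that contains $c$ then contains both of its neighbors, while a row that misses $c$ misses one of them.

\section{The cluster tree}

The {\em depth} of a gap is the number of rows that pass through it, except that the outer gaps are given
depth $-1$. By $(*)$, the depth of any other gap is the least height of a position in it.

\begin{definition}
For an integer $h\geq 0$, join two columns if at least $h$ rows contain both. A {\em cluster} is a
component of this graph, for some $h$.
\end{definition}

The clusters do not depend on the ordering. A row that contains two columns passes through every gap
between them, so in any valid ordering we get the components for $h$ by cutting at the gaps of depth
below $h$. Therefore clusters are solid, and {\em an interval is a cluster if and only if each of its inner
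gaps is deeper than both of its bounding gaps.}

Under inclusion, the clusters form the {\em cluster tree}, whose leaves are the single columns. The {\em
level} of any other cluster $Z$ is the least depth of its inner gaps. The children of $Z$ are the clusters
$Y\subsetneq Z$ whose bounding gaps both have depth at most the level of $Z$. The word {\em node} will
always refer to the PQ tree.

Let $\cl(J)$ be the smallest cluster containing the interval $J$. For a gap $g$ that is not outer, let
$\cl(g)$ be the smallest cluster containing both columns next to $g$. The gap $g$ separates two children
of $\cl(g)$. The cluster tree is not stored. By Lemma~\ref{lem:word}, it takes $O(\log N)$ time to find
$\cl(J)$, the parent of a cluster, or the child that contains a given column. Binary search on $h$ lets
us search the chain of clusters containing $J$ in $O(\log^2 N)$ time.

\medskip
{\bf Example:} {\em Take columns $c_1,\ldots,c_p$, the rows $\{c_1,\ldots,c_i\}$ for $2\leq i<p$, and
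the row $R=\{c_1\}$. The internal nodes of the PQ tree form a path of $p-1$ P nodes. Adding $c_p$ to $R$
replaces them all by one Q node. The only change to the cluster tree is that $\{c_1,\ldots,c_{p-1}\}$
ceases to be a cluster.}

\begin{lemma}\label{lem:nodes}
Every Q node is a cluster, and so is every child of a P node.
\end{lemma}
\begin{proof}
Let $U$ be a node that is not a cluster, and let $\mS$ be the set of rows that properly contain $U$. Since
$U$ is free, its bounding gaps have depth at most $|\mS|$. Some inner gap therefore has depth at most
$|\mS|$, and the rows through it are exactly those of $\mS$. This gap cuts $U$ into $U_1$ and $U_2$. Every
row that meets $U$ lies in $U_1$, lies in $U_2$, or belongs to $\mS$.

Exchanging $U_1$ and $U_2$ therefore gives a valid ordering. It either breaks up a child of $U$ or shifts
the children cyclically. Neither is possible at a Q node, which has at least three children.

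Suppose $U$ is a child of a P node $V$, and let $U'$ be a sibling. By Proposition~\ref{prop:solid}, a row
that meets $V$ lies in one child of $V$ or contains $V$. Moving $U'$ between $U_1$ and $U_2$ therefore gives
a valid ordering. This contradicts the solidity of $U$. \qed
\end{proof}

The next two lemmas say that, where there is no intervening cluster, one or two reversals accomplish
whatever any reordering can. For intervals $Y\subseteq Z$, the {\em arms} of $Y$ in $Z$ are the two intervals
that consist of $Y$ and all columns of $Z$ on one side of it.

\begin{lemma}\label{lem:end}
Let $Y\subsetneq Z$ be solid sets with no cluster strictly between them.
\begin{enumerate}
\item If $Y$ is at an end of $Z$ in some valid ordering, but not in the current one, then one of its arms is free.
\item Let $Y$ be at an end of $Z$, and let a solid set $X$ be at an end of $Y$ but not of $Z$. If $X$ is at an
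end of $Z$ in some valid ordering, then $Y$ is free.
\end{enumerate}
\end{lemma}
\begin{proof}
A Q node that properly contains $Y$ is a cluster and does not overlap $Z$, so it contains $Z$.

(1) Let $U=\up(Y)$. If $U$ were a Q node, $Y$ and $Z$ would be unions of its children, and $Y$ would be at an
end of $Z$ in all valid orderings or in none. So $U$ is a P node, and $U\subseteq Z$. If $U\neq Z$, then $U$ is
not a cluster, so its parent is a Q node by Lemma~\ref{lem:nodes}. Then $U$ and $Z$ are unions of children of
that node. Since $U$ is at an end of $Z$ in some valid ordering, it is so in all. In either case, one arm of $Y$
is a union of children of $U$, and is free.

(2) Otherwise $Y$ consists of at least two children of the Q node $\up(Y)$, and $Z$ is a larger union of its
children. The set $X$ overlaps no node, so it misses both the first and the last of the children in $Z$. It
lies between them in every valid ordering, a contradiction. \qed
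\end{proof}

\begin{lemma}\label{lem:adjacent}
Let $Y$ and $Y'$ be disjoint solid sets such that every cluster that properly contains one of them meets the other.
\begin{enumerate}
\item If they are adjacent in some valid ordering, and a nonempty set $J$ of columns lies between them in the
current one, then $Y\cup J$ or $J\cup Y'$ is free.
\item Let them be adjacent, and let a solid set $X$ be at an end of $Y$ but not adjacent to $Y'$. If $X$ is
adjacent to $Y'$ in some valid ordering, then $Y$ is free.
\end{enumerate}
\end{lemma}
\begin{proof}
A Q node that properly contains one of the two sets is a cluster, so it meets the other, and hence contains it.

(1) Let $V$ be the lowest node containing $Y\cup Y'$. If $\up(Y)=V$, let $U=Y$. Otherwise let $U=\up(Y)$. In the
second case, $U$ misses $Y'$, so it is not a cluster. By Lemma~\ref{lem:nodes}, it is a P node whose parent is a Q
node, and this parent must be $V$. Define $U'$ from $Y'$ in the same way.

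If $V$ is a P node, then $Y$ and $Y'$ are among its children, and $Y\cup J$ is a union of its children. If $V$ is a
Q node, then $U$ and $U'$ are disjoint unions of its children. They are adjacent in some valid ordering, hence in all,
so $J\subseteq U\cup U'$. If $U'=Y'$, then $Y\cup J$ is a union of children of the P node $U$, and we are done. The
case $U=Y$ is symmetric.

It remains to exclude the case where $U\neq Y$ and $U'\neq Y'$. Let $\mS$ and $\mS'$ be the sets of rows that
properly contain $U$ and $U'$, respectively. If $\mS=\mS'$, these two children of a Q node could be exchanged, which
is impossible. So we may assume $\mS\not\subseteq\mS'$. The gap between $U$ and $U'$ has depth
$|\mS\cap\mS'|<|\mS|$, while the inner gaps of $U$ have depth at least $|\mS|$. Some cluster therefore contains $U$
and misses $Y'$, a contradiction.

(2) Otherwise $Y$ consists of at least two children of the Q node $\up(Y)$, which contains $Y'$. The set $X$ misses
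the child in $Y$ that is next to $Y'$. That child separates $X$ from $Y'$ in every valid ordering, a contradiction. \qed
\end{proof}

\section{Updating a matrix that has the consecutive-ones property}

Applying Lemma~\ref{lem:end} at each cluster on a path could take $\Omega(N)$ reversals. To avoid this, we keep the
ordering in a form where nearly all of them have been done in advance. A child $Y$ of a cluster $Z$ is {\em heavy} if
$|Y|>|Z|/2$, and {\em light} otherwise. A path to the root has at most $\log_2 N$ light clusters. A heavy child contains
the middle column of its parent, so it is found in $O(\log N)$ time.

\begin{definition}
Let $Y$ be the heavy child of a cluster $Z$. There is a {\em defect of the first kind} at $Z$ if $Y$ is not at an end of
$Z$ and one of its arms is free. There is a {\em defect of the second kind} at $Z$ if $Y$ is free, $Y$ is at one end of
$Z$, and $Y$ has a heavy child $W$ at its opposite end. A valid ordering is {\em straight} if it has no defects.
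\end{definition}

Between updates, the ordering is straight. The procedure for changing an entry is Algorithm~\ref{alg:flip}. It first tries
to reach an ordering that is valid both before and after the change, by calling {\tt MoveToEnd} or {\tt MakeAdjacent}. If
there is no such ordering, it calls {\tt Relocate}. The procedure {\tt Straighten} removes the defects that these steps create.

\begin{algorithm}
\KwData{A straight ordering of $M$, a row $R$ and a column $c$.}
\KwResult{The entry $(R,c)$ is changed if the new matrix has the consecutive-ones property. In either case, the ordering is straight.}
\If{$R\subseteq\{c\}$, {\bf or} $c\in R$ and {\tt MoveToEnd}$(\{c\},R)$ succeeds, {\bf or} $c\notin R$ and {\tt MakeAdjacent}$(\{c\},R)$ succeeds}{
  change the entry by an edit\;
  {\tt Straighten}\;
  accept and return\;
}
{\tt Straighten}\;
accept if {\tt Relocate}$(R,c)$ succeeds, and refuse otherwise\;
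\caption{{\tt Flip}$(R,c)$\label{alg:flip}}
\end{algorithm}

\subsection{{\tt MoveToEnd} and {\tt MakeAdjacent}}

\begin{algorithm}
\KwData{Solid sets $X\subseteq T$, with no defect at any cluster contained in $T$.}
\KwResult{$X$ is at an end of $T$, or the call fails.}
\While{$X$ is not at an end of $T$}{
  $Y\longleftarrow$ the largest set, among $X$ and the clusters between $X$ and $T$, that has $X$ at an end\;
  $Z\longleftarrow$ the smallest cluster properly containing $Y$ if it lies in $T$, and $T$ otherwise\;
  \If{$Y$ is not at an end of $Z$}{reverse a free arm of $Y$ in $Z$, or fail if there is none\;}
  \If{$X$ is not at an end of $Z$}{reverse $Y$, or fail if it is not free\;}
}
\caption{{\tt MoveToEnd}$(X,T)$\label{alg:end}}
\end{algorithm}

\begin{lemma}\label{lem:endCorrect}
{\tt MoveToEnd}$(X,T)$ (Algorithm~\ref{alg:end}) succeeds if and only if some valid ordering has $X$ at an end of $T$.
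\end{lemma}
\begin{proof}
Only free intervals are reversed, so the ordering stays valid. A completed iteration puts $X$ at an end of $Z$, so the sets
$Y$ grow and the loop terminates. An ordering that has $X$ at an end of $T$ has both $X$ and $Y$ at an end of $Z$. No cluster
lies strictly between $Y$ and $Z$, so if such an ordering exists, Lemma~\ref{lem:end} rules out both failures. \qed
\end{proof}

\begin{lemma}\label{lem:endTime}
{\tt MoveToEnd} makes $O(\log N)$ reversals and takes $O(\log^3 N)$ time.
\end{lemma}
\begin{proof}
An iteration takes $O(\log^2 N)$ time. When it begins, all earlier reversals lie within its set $Y$, so $Y$ still occupies its
original place in $Z$. It follows that if $Y$ is the heavy child of a cluster $Z$, no arm is reversed: otherwise $Z$ would have
had a defect of the first kind at the start of the call.

Consider a completed iteration other than the first two and the last. Then $Z$ is a cluster, $Y$ is a child of $Z$, and $Y$ has a
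child $W$ that contains $X$. Suppose $Y$ and $W$ are both heavy. No arm is reversed, so $Y$ is at one end of $Z$, $W$ is at the
opposite end of $Y$, and $Y$ is free. The only earlier iteration that could have acted outside $W$ is one that had $W$ and $Y$ in
the roles of $Y$ and $Z$. Since $W$ is heavy, that iteration reversed no arm. So $W$ also occupies its original place, and $Z$ had
a defect of the second kind at the start of the call, a contradiction.

Thus $Y$ or $W$ is light. Each light cluster containing $X$ accounts for at most two iterations. \qed
\end{proof}

For disjoint solid sets $X$ and $X'$ in a straight ordering, {\tt MakeAdjacent}$(X,X')$ proceeds as follows. Let $Y$ be the largest
set among $X$ and the clusters that contain $X$ and miss $X'$. Define $Y'$ symmetrically. Since clusters do not overlap, $Y$ and $Y'$
are disjoint.
\begin{enumerate}
\item Call {\tt MoveToEnd}$(X,Y)$ and {\tt MoveToEnd}$(X',Y')$.
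\item If a nonempty set $J$ lies between $Y$ and $Y'$, reverse $Y\cup J$ or $J\cup Y'$, choosing one that is free.
\item If $X$ is not adjacent to $Y'$, reverse $Y$. If $X'$ is not adjacent to $Y$, reverse $Y'$.
\end{enumerate}
It fails if either call fails, or if a step requires reversing an interval that is not free.

\begin{lemma}\label{lem:adjCorrect}
{\tt MakeAdjacent}$(X,X')$ succeeds if and only if $X$ and $X'$ are adjacent in some valid ordering. It makes $O(\log N)$ reversals
and takes $O(\log^3 N)$ time.
\end{lemma}
\begin{proof}
On success, $X$ and $X'$ are adjacent. Conversely, in a valid ordering where they are adjacent, the gap between them also bounds $Y$ and
$Y'$. Then Step~1 succeeds by Lemma~\ref{lem:endCorrect}, and Steps~2 and~3 succeed by Lemma~\ref{lem:adjacent}. The first call changes
nothing inside $Y'$, so Lemma~\ref{lem:endTime} applies to both calls. \qed
\end{proof}

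\subsection{{\tt Straighten}}

We now show that reversals and edits create defects in few places, and that these places can be found.

\begin{lemma}\label{lem:reversal}
Reversing a free interval $J$ with $|J|>1$ can create defects only at $\cl(J)$ and, of the second kind, at its parent. If $J$ is a
cluster, only the latter can occur.
\end{lemma}
\begin{proof}
A row through a bounding gap of $J$ contains $J$. Hence no bounding gap of $J$ is deeper than an inner gap, and $J$ is a union of
children of $\cl(J)$. Each cluster within $J$ is reflected together with its descendants, which neither creates nor removes a defect at
it. Every other cluster keeps its place. A defect of the first kind depends on the places of a cluster and one child, and a defect of the
second kind also on the place of one grandchild. The claim follows. \qed
\end{proof}

To {\em mend} a cluster $Z$, we do the following in order. If $Z$ has a defect of the first kind, reverse a free arm of its heavy child. If
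$Z$ now has a defect of the second kind, reverse its heavy child. If the parent of $Z$ now has a defect of the second kind, reverse the heavy
child of the parent. By Lemma~\ref{lem:reversal}, mending leaves no defect at $Z$ and no new defect anywhere. It takes $O(\log^2 N)$ time.

\begin{definition}
For a gap $g$, let $\mB(g)$ consist of $\cl(g)$, if $g$ is not outer, and of every cluster $Z$ that has a child of size at most $2|Z|/3$
containing a column next to $g$. A cluster is {\em near} $g$ if it is a member of $\mB(g)$, or the parent or grandparent of one.
\end{definition}

\begin{lemma}\label{lem:near}
In $O(\log^2 N)$ time, we can list $O(\log N)$ clusters that include all those near $g$.
\end{lemma}
\begin{proof}
Let $d_0=0$ and $d_{i+1}=d_i+\lceil (d_i+1)/4\rceil$. Let $x$ be a column next to $g$, and let $Y$ be a child of $Z$ with $x\in Y$ and
$|Y|\leq 2|Z|/3$. On one side of $Y$ there are at least $\lceil |Y|/4\rceil$ columns of $Z$. Let $t<|Y|$ be the distance from $x$ to the last
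column of $Y$ on that side, and choose $i$ with $d_i\leq t<d_{i+1}$. Then $d_{i+1}\leq t+\lceil |Y|/4\rceil$. The column $y$ at distance
$d_{i+1}$ from $x$ on that side is therefore in $Z\setminus Y$, and $Z$ is the smallest cluster containing $x$ and $y$. There are
$O(\log N)$ such pairs to try. Add $\cl(g)$ and the parents and grandparents. \qed
\end{proof}

The next lemma expresses the stability of the cluster tree. An edit can make $\Omega(N)$ clusters free, but most of them are already aligned.

\begin{lemma}\label{lem:local}
Suppose that, after an edit, there is a defect at a cluster $Z$ that is near no edit gap. Then before the edit there was a defect at a cluster
with the same first and last columns.
\end{lemma}
\begin{proof}
Let $Y$ be the heavy child of $Z$ and, if the defect is of the second kind, let $W$ be the heavy child of $Y$. Call these two or three sets the
clusters of the defect. None of them is in $\mB(g)$ for an edit gap $g$.

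We first claim that none of them is bounded by an edit gap $g$. Suppose $g$ bounds $Z$, and let $x$ be the column of $Z$ next to $g$. By the
definition of a defect, either $x\notin Y$, or the defect is of the second kind and $x\in Y\setminus W$. So $x$ lies in a light child of $Z$ or of
$Y$, and $Z$ or $Y$ is in $\mB(g)$. If $g$ bounds $Y$ but not $Z$, then $Z=\cl(g)$. If $g$ bounds $W$ but not $Y$, then $Y=\cl(g)$. This proves the claim.

Let $J$ be the free interval in the definition of the defect, either an arm or $Y$ itself. By the claim, no edit gap bounds $J$.

{\em Case 1: the entry $(R,c)$ was changed.} If $R\subseteq\{c\}$, no depth or overlap has changed. Otherwise, let $a$ be the neighbor of $c$ in
$R\setminus\{c\}$. The only gap whose depth changed is the gap $g$ between $a$ and $c$, and it changed by one. Let $U$ be a cluster of the defect. If
$g$ is an inner gap of $U$, its new depth exceeds the level of $U$, since $U\neq\cl(g)$. Its old depth was therefore at least that level. Thus $U$ was
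a cluster before the edit, with the same level and the same bounding depths. Consequently, $Y$ was the heavy child of $Z$, and $W$ was that of $Y$.

The interval $J$ either misses both $a$ and $c$, or contains $c$ and both of its neighbors, one of which is outside $R$. In both cases, the entry $(R,c)$
has no effect on whether $R$ overlaps $J$. So $J$ was free, and the defect was present.

{\em Case 2: a dominated column $c$ was inserted or deleted.} Since $c$ is dominated by a neighbor, the depth of the gap left by its removal is the smaller
of the depths of the two gaps next to it. Each cluster of the defect therefore corresponds to an earlier cluster with the same first and last columns, the
same level and the same bounding depths. The parent relations among them are the same.

Suppose the edit lies inside $Z$. Since $Z\notin\mB(g)$, it lies in a child of size greater than $2|Z|/3$, which must be $Y$. If $c$ was deleted, putting
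it back leaves $Y$ heavy. If $c$ was inserted, then $|Z|\geq 3$, so $|Y|>2|Z|/3\geq(|Z|+1)/2$, and $Y$ is heavy without $c$. The same argument applies to $W$
as a child of $Y$.

Finally, $J$ either includes the place of $c$ and both of its neighbors, or includes none of these. A row that contains $c$ contains a neighbor of $c$, and a
row that misses $c$ does not contain two of them. Hence $c$ has no effect on whether a row overlaps $J$. So $J$ was free, and the defect was present. \qed
\end{proof}

\begin{lemma}\label{lem:straighten}
Suppose a straight ordering has undergone $O(\log N)$ reversals of free intervals, followed by at most one edit. It can be made straight in $O(\log^3 N)$ time.
\end{lemma}
\begin{proof}
We record a cluster by two columns such that it is the smallest cluster containing both. Reversals do not affect such a record. For each reversed interval $J$,
record $\cl(J)$ and its parent. By Lemma~\ref{lem:reversal}, these include all clusters that have defects before the edit.

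If there is an edit, then just before it, replace each record by the current first and last columns of its cluster. Just after it, discard any record that names a
deleted column, and add the clusters that Lemma~\ref{lem:near} gives for the edit gaps. By Lemma~\ref{lem:local}, the $O(\log N)$ records include every cluster that
has a defect. Mend them one after another. \qed
\end{proof}

This is the procedure {\tt Straighten}. From now on, it is understood to follow every edit, and every call to {\tt MoveToEnd} or {\tt MakeAdjacent} by an update
procedure that is not followed by an edit.

\subsection{{\tt Relocate}}

Let $M'$ be the result of changing the entry $(R,c)$ of $M$. When {\tt Flip} calls {\tt Relocate}, no ordering is valid for both matrices. The matrix $M'$ may have
the consecutive-ones property nonetheless.

\medskip
{\bf Example:} {\em With rows $\{a',a\}$, $\{b,b'\}$, $\{c,a',a\}$ and $R=\{a,b\}$, the only valid ordering, up to reversal, is $(c,a',a,b,b')$. After $c$ is added to
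$R$, it is $(a',a,c,b,b')$.}
\medskip

Let $\mK$ be the set of rows other than $R$ that contain $c$ and at least one more column. Let $\mO$ be the set of rows other than $R$ that miss $c$. In the next lemma,
$R$ denotes the row as it is in $M$.

\begin{lemma}\label{lem:move}
Suppose $M'$ has the consecutive-ones property, but no ordering is valid for both $M$ and $M'$. Then every valid ordering of $M$ has a gap $g$ such that:
\begin{enumerate}
\item no row of $\mO$ passes through $g$;
\item every row of $\mK$ contains all columns between $c$ and $g$;
\item if $c\notin R$, then $g$ is an inner gap of $R$, and if $c\in R$, then a column outside $R$ lies between $R$ and $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R_0=R\setminus\{c\}$. Let $\pi^+$ be a valid ordering of the matrix where the entry is 1, and $\pi^-$ one of the matrix where it is 0, chosen so that one of them is the
given ordering. Neither is valid for the other matrix. Hence, in $\pi^+$, the column $c$ has two neighbors $a,b\in R_0$, and in $\pi^-$, the neighbor $e$ of $c$ on the side of
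$R_0$ is not in $R_0$. Choose names and directions so that $c,e,a,b$ occur from left to right in $\pi^-$.

Let $I$ be the set of columns that belong to every row of $\mK$. It contains $c$ and is an interval in both orderings. By $\pi^+$, each row of $\mK$ contains $a$ or $b$. By
$\pi^-$, it then contains $e$ and $a$. So $e,a\in I$. The $\mO$-components are intervals in both orderings, and $\{c\}$ is one of them. By $\pi^+$, the columns $a$ and $b$ lie
in different $\mO$-components. We will choose $g$ to bound an $\mO$-component, which gives the first condition.

Suppose the given ordering is $\pi^-$. Let $f$ be the rightmost column of the $\mO$-component of $a$, and let $g$ be the gap to its right. This gap is between $a$ and $b$, so
$f\in R_0$ and the third condition holds. The second holds if $f\in I$. If $f\notin I$, then $b\notin I$. In $\pi^+$, the columns $e$ and $f$ are then both on the same side of
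$c$ as $a$, with $e$ inside $I$ and $f$ outside. So $e$ lies between $f$ and $c$, and therefore belongs to $R_0$, a contradiction.

Suppose the given ordering is $\pi^+$. Starting from $e$ and moving away from $R$, let $f$ be the last column of the $\mO$-component of $e$, and let $g$ be the gap beyond it. Then
$f\notin R$ and the third condition holds. Again, the second holds if $f\in I$. In $\pi^-$, this component begins at $e$, and $I$ contains all columns from $e$ to $a$. If
$f\notin I$, then $f$ is to the right of $a$ in $\pi^-$, and since $f\notin R_0$, it is to the right of $b$. The component then contains both $a$ and $b$, a contradiction. \qed
\end{proof}

The {\em block} of $c$ consists of the token $c$ and the tokens of the rows equal to $\{c\}$. By $(*)$, it is a self-contained segment, and it is found by binary search.
{\tt Relocate}$(R,c)$ proceeds as follows.

\begin{enumerate}
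\item Remove the tokens of $R$ temporarily. Let $h$ be the height just outside the block. On each side of the block, find the nearest position of height at most $h$ that lies in a
gap satisfying the third condition of Lemma~\ref{lem:move}.
\item Choose one of these positions, $p$, such that the segment between the block and $p$ is self-contained. Put back the tokens of $R$. If there is no such $p$, fail.
\item Insert a new column $c'$ at $p$, by an edit.
\item Exchange the block of $c$ with the token $c'$. Then delete $c'$, by an edit.
\end{enumerate}

\begin{lemma}\label{lem:relocate}
If no ordering is valid for both $M$ and $M'$, then {\tt Relocate} succeeds exactly when $M'$ has the consecutive-ones property, and it then produces $M'$. It takes
$O(\log^3 N)$ time.
\end{lemma}
\begin{proof}
Suppose $M'$ has the property, and let $g$ be given by Lemma~\ref{lem:move}. It is not next to $c$; assume it is to the right. Let $q$ be the position in $g$ just after the closing
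tokens of rows of $\mO$, or the first position of $g$ if there are none. These rows begin after $c$, so by $(*)$, $q$ precedes the closing tokens of rows of $\mK$. By the first two
conditions, the segment from the block to $q$ is self-contained, so all heights in it are at least $h$, and $q$ has height $h$. Step~1 therefore finds a position of height exactly $h$
that is no farther than $q$. Up to that position, every closing token of the segment is preceded by its mate, and the numbers of opening and closing tokens are equal. So Step~2 does not fail.

Conversely, suppose Step~2 finds $p$. The rows containing the new column $c'$ are those of $\mK$, together with $R$ if and only if $c\notin R$. This column is dominated by its neighbor on
the side of $c$, so Step~3 is an edit. The exchange in Step~4 transfers the rows of size one and swaps the names of the two columns. It changes no depth and no overlap, so the ordering
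stays straight. Now $c$ has its entries from $M'$, and $c'$ has the old entries of $c$, apart from the rows of size one. The column $c'$ is dominated by the column that, in Step~2, was the
neighbor of $c$ on the side of $p$. (If $c$ was in $R$, it was not at an end of $R$.) It agrees with $c$ except on $R$ and on rows of size one. Its deletion is therefore an edit, and it
leaves $M'$.

The time bound follows from Lemmas~\ref{lem:word} and~\ref{lem:straighten}. \qed
\end{proof}

\begin{lemma}\label{lem:flip}
{\tt Flip} meets its specification and takes $O(\log^3 N)$ time.
\end{lemma}
\begin{proof}
If $R\subseteq\{c\}$, every valid ordering of $M$ is valid for $M'$. Otherwise, a valid ordering of $M$ is valid for $M'$ exactly when $c$ is at an end of $R$, if $c\in R$, or adjacent to
$R$, if $c\notin R$. Apply Lemmas~\ref{lem:endCorrect}, \ref{lem:endTime}, \ref{lem:adjCorrect}, \ref{lem:straighten} and~\ref{lem:relocate}. \qed
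\end{proof}

\subsection{{\tt InsertRow} and {\tt InsertColumn}}

To insert a row $X$, we begin with an empty row and add its columns by calls to {\tt Flip}. The order matters, since each intermediate matrix must have the consecutive-ones property.

\begin{lemma}\label{lem:substitute}
Let $F$ be a union of children of a cluster $V$. Let $\pi$ and $\sigma$ be valid orderings, with $F$ an interval of $\sigma$. The columns of $F$ can be rearranged within $\sigma$ into their
order in $\pi$, or its reverse, so that the result is valid.
\end{lemma}
\begin{proof}
Let $U$ be the lowest node containing $V$, so that $V$ is a union of children of $U$. Call a node {\em mixed} if it meets $F$ but does not lie in $F$. A mixed node properly below $U$ is a proper
subset of $V$. It is not a cluster, since a cluster would lie in one child of $V$. By Lemma~\ref{lem:nodes}, it is a P node and its children are clusters, so none of them is mixed. If $U$ is a
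P node, its children are not mixed, for the same reason.

If $U$ is a Q node, reverse $\pi$ if necessary so that its children have the same order in $\pi$ and $\sigma$. Now alter $\sigma$ as follows. At each node that lies in $F$, order the children as
in $\pi$. At each mixed P node at or below $U$, the children that lie in $F$ are consecutive; order them as in $\pi$. The result is valid, and $F$ occupies the same places. Any two columns of $F$
are now ordered as in $\pi$, since this is true at the lowest node containing both. \qed
\end{proof}

{\tt InsertRow}$(X)$ works as follows. Let $\pi$ be the ordering at the start of the call. If $X$ consists of all columns, add them in this order. Otherwise, find the maximal clusters contained in
$X$, and group them by their parents $V_1,V_2,\ldots$, numbered so that $|V_1|\geq|V_2|\geq\cdots$. Let $F_i$ be the union of the group of $V_i$. For each $i$ in turn, try to add the columns of $F_i$
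in their order in $\pi$. If a call to {\tt Flip} is refused, undo this attempt and try the reverse order. If that also fails, undo everything and refuse.

\begin{lemma}\label{lem:row}
{\tt InsertRow}$(X)$ succeeds exactly when the new matrix has the consecutive-ones property. It takes $O((|X|+1)\log^3 N)$ time.
\end{lemma}
\begin{proof}
After sorting $X$, we find the groups with one binary search per column. There are $O(|X|)$ calls to {\tt Flip}, and success implies the property.

Conversely, let $\sigma$ be a valid ordering of $M$ in which $X$ is an interval, and let $X_j=F_1\cup\cdots\cup F_j$. If $i>j\geq 1$, then $V_i$ misses $X_j$. Otherwise, since $V_i\not\subseteq X$, it
would properly contain a cluster of an earlier group, hence properly contain that group's parent, contrary to the numbering. So $V_i$ overlaps $X$, and $V_i\cap X$ is at an end of $X$ in $\sigma$. We
obtain $X_j$ from $X$ by removing these sets for all $i>j$. Therefore $X_j$ is an interval of $\sigma$.

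It follows that $F_1$ is an interval of $\sigma$ and that, for $j>1$, $F_j=X_j\cap V_j$ is an interval adjacent to $X_{j-1}$. Rearrange $F_j$ by Lemma~\ref{lem:substitute}. In one of the two attempts for
$F_j$, every intermediate row is an interval of the resulting ordering, so this attempt succeeds. \qed
\end{proof}

\begin{lemma}\label{lem:column}
A column with $k$ 1's can be inserted, or correctly refused, in $O((k+1)\log^3 N)$ time.
\end{lemma}
\begin{proof}
Let $\mK$ now be the set of nonempty rows that are to contain the new column, and let $\mO$ be the set of rows that are to miss it. Call a gap {\em suitable} if no row of $\mO$ passes through it and every
row of $\mK$ contains a column next to it. The insertion is possible exactly when some valid ordering $\sigma$ has a suitable gap. Once the current ordering has one, we insert a column token in it, between
the closing and opening tokens. This is an edit. We then add the missing 1's by calls to {\tt Flip}. None is refused, since the ordering just obtained is valid for all the intermediate matrices.

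It remains to reach a suitable gap if $\sigma$ exists. If $\mK$ is empty, an outer gap is suitable. Otherwise, let $A$ be a row of $\mK$ that ends first, and $B$ one that begins last.

Suppose $A$ meets $B$. Then $I=\bigcap\mK$ is nonempty and solid. If no row of $\mO$ passes through some inner gap of $I$, that gap is suitable. Otherwise, $I$ lies in one $\mO$-component $U$, and the
suitable gaps of any valid ordering are those that bound both $I$ and $U$. We call {\tt MoveToEnd}$(I,U)$. The inner gap, or the set $U$, is found by removing the tokens of $\mK$ temporarily and searching
for positions of height zero.

Suppose $A$ and $B$ are disjoint. Let $I_A$ be the intersection of the rows of $\mK$ that meet $A$. It contains the last column of $A$, so it is solid. Define $I_B$ symmetrically. In $\sigma$, the suitable gap
is between a column $a\in A$ and a column $b\in B$. A row of $\mK$ that meets $A$ contains $a$, and one that meets $B$ contains $b$. So $I_A$ and $I_B$ are adjacent in $\sigma$, each row of $\mK$ contains one
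of them, and no row of $\mO$ meets both. Hence {\tt MakeAdjacent}$(I_A,I_B)$ succeeds and leaves a suitable gap between them. We check this gap by examining the rows of $\mK$ and comparing the number that pass
through it with its depth. If the call or the check fails, we refuse. \qed
\end{proof}

\begin{theorem}\label{thm:matrix}
A matrix with the consecutive-ones property that has $N$ rows and columns in total can be maintained deterministically in $O(N)$ space, together with a valid ordering, with the following worst-case bounds.
Changing an entry takes $O(\log^3 N)$ time. Inserting or deleting a row or column with $k$ 1's takes $O((k+1)\log^3 N)$ time. An update is refused exactly when it would destroy the property. The rank of a column,
or the first and last columns of a row, can be reported in $O(\log N)$ time.
\end{theorem}
\begin{proof}
We start from the empty matrix. By Lemmas~\ref{lem:word}, \ref{lem:flip}, \ref{lem:row} and~\ref{lem:column}, only the deletions remain. To delete a row, repeatedly remove its current last column by {\tt Flip}.
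To delete a column $c$, repeatedly take a row that begins or ends at $c$, which is found among the two tokens next to $c$, and remove $c$ from it. After at most $k$ steps there is no such row, and deleting $c$
is an edit. \qed
\end{proof}

\section{Updating an interval graph}

We apply the structure to the clique matrix of $G$, and use the same names for vertices and their rows, and for cliques and their columns. An interval graph has at most $n$ cliques, so $N\leq 2n$. The rows form
an interval model. An edge update may create or destroy a clique with $\Omega(n)$ vertices, so we cannot afford to list its members. We show that a constant number of edits and calls to {\tt Flip} suffices.

\begin{lemma}\label{lem:insertEdge}
An edge insertion can be carried out, or correctly refused, in $O(\log^3 n)$ time.
\end{lemma}
\begin{proof}
Let $u$ and $v$ be nonadjacent, and let $S$ be the set of their common neighbors. Since $G$ has no chordless cycle of length four, the members of $S$ are pairwise adjacent. The insertion creates the clique
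$K=S\cup\{u,v\}$. It destroys $K_u=S\cup\{u\}$ and $K_v=S\cup\{v\}$ if they are cliques of $G$, and no others.

Let $x$ and $y$ be the columns of $u$ and $v$ that are nearest to each other. The rows containing both are those of $S$. So $K_u$ is a clique exactly when every row other than $u$ that contains $x$ also contains
$y$, and then $K_u=x$. We test this by removing the tokens of $u$ temporarily and finding the extreme mates of the segment between $x$ and $y$. We test $K_v$ in the same way.

If neither is a clique, then in any valid ordering of the new matrix, $u$ and $v$ extend from $K$ to opposite sides. We call {\tt MakeAdjacent}$(u,v)$, and refuse if it fails. Otherwise, the rows through the gap
between $u$ and $v$ are those of $S$. We insert the column $S$ there by an edit, and add $u$ and $v$ by two calls to {\tt Flip}, which are accepted.

If exactly one is a clique, say $K_u$, the update is {\tt Flip}$(v,K_u)$.

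If both are cliques, choose names so that $u$ has only one column, or else both $u$ and $v$ have several. In the new clique matrix, $u$ and $v$ share only $K$. So $K$ is at an end of $u$ in any valid ordering, and a
column $K_v$ can be placed next to it. Thus the new clique matrix has the consecutive-ones property if and only if it does with $K_v$ added. The latter matrix is the result of {\tt Flip}$(v,K_u)$. If this is accepted,
we delete $K_v$. This is an edit, since $K_v$ is dominated by $K$ and differs from it only in row $u$. \qed
\end{proof}

\begin{lemma}\label{lem:deleteEdge}
An edge deletion can be carried out, or correctly refused, in $O(\log^3 n)$ time.
\end{lemma}
\begin{proof}
If $u$ and $v$ share two cliques, they have two nonadjacent common neighbors. Deleting $uv$ would create a chordless cycle, so we refuse. Otherwise, let $K$ be their only common clique. It is replaced by those of
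$K\setminus\{u\}$ and $K\setminus\{v\}$ that lie in no other clique; say that these {\em survive}. The set $K\setminus\{u\}$ survives exactly when some row other than $u$ begins at $K$ and some row other than $u$ ends
at $K$. This can be read from the two tokens on each side of $K$.

If exactly one set survives, the update is one call to {\tt Flip}.

If both survive, we duplicate $K$ by inserting a token beside it. Since $u$ and $v$ shared only $K$, it was at an end of one of them, say $u$. Removing $u$ from one copy is therefore accepted. Removing $v$ from the other
copy gives the new clique matrix. If this is refused, we restore $u$ and delete the duplicate by an edit.

If neither survives, they lie in different neighbors of $K$. Then $u$ and $v$ extend from $K$ to opposite sides, and every other row of $K$ contains both neighbors. We remove $u$ and $v$ from $K$ by two calls to
{\tt Flip}, which are accepted. In the original ordering, no row now begins or ends at this column, so deleting it is an edit. \qed
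\end{proof}

\begin{lemma}\label{lem:vertex}
Inserting or deleting a vertex $w$ of degree $d$ takes $O((d+1)\log^3 n)$ time.
\end{lemma}
\begin{proof}
Let $G$ be the graph without $w$, let $G'$ be the graph with it, and let $A$ be the neighborhood of $w$. The cliques of $G'$ are the cliques of $G$ that are not contained in $A$, and the sets $Q\cup\{w\}$, where $Q$ is a
clique of $G[A]$. (Take $Q=\emptyset$ if $A$ is empty.) There are at most $d+1$ such sets $Q$. Call $Q$ {\em new} if it is not a clique of $G$.

If $G'$ is an interval graph and $Q$ is new, then $Q\cup\{w\}$ is at an end of row $w$. Indeed, $Q$ lies in another column, hence in a neighboring one, and that neighbor cannot also contain $w$. So at most two sets are new.

To insert $w$, sort the tokens of the rows in $A$. The sets $Q$ correspond to the places where an opening token is followed directly by a closing token in this list, and a scan gives their sizes. Comparing $|Q|$ with the
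height at a column between those two tokens tells whether $Q$ is new. If more than two are new, refuse. Otherwise, insert the new ones as columns, and then insert the row $w$, by Theorem~\ref{thm:matrix}. Each of the resulting
matrices is a submatrix of the clique matrix of $G'$, so a refusal is correct; in that case, we delete the inserted columns.

To delete $w$, note its first and last columns and delete its row. Then delete each of these columns at which no row begins or no row ends, since these are the dominated ones. Each has at most $d$ 1's. \qed
\end{proof}

Lemmas~\ref{lem:insertEdge}, \ref{lem:deleteEdge} and~\ref{lem:vertex} give the main result for graphs.

\begin{theorem}\label{thm:graph}
An interval graph on $n$ vertices can be maintained deterministically in $O(n)$ space, together with an interval model, with the following worst-case bounds. Inserting or deleting an edge takes $O(\log^3 n)$ time. Inserting or
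deleting a vertex of degree $d$ takes $O((d+1)\log^3 n)$ time. An update is refused exactly when the result would not be an interval graph. The interval of a vertex can be reported in $O(\log n)$ time.
\end{theorem}

The bound for edges is within a factor of $O(\log^2 n)$ of the best possible. This follows from a theorem of P\u{a}tra\c{s}cu and Demaine~\cite{PD06}: in the cell-probe model with $O(\log n)$-bit cells, supporting edge updates and
connectivity queries takes $\Omega(\log n)$ amortized time per operation, even if the graph is always a disjoint union of paths.

\begin{proposition}\label{prop:lower}
In that model, fully dynamic recognition of interval graphs takes $\Omega(\log n)$ amortized time per proposed edge update.
\end{proposition}
\begin{proof}
A disjoint union of paths is an interval graph. To decide whether $u$ and $v$ are connected, first check directly whether their distance is at most two. If it is not, consider each of the at most four ways of keeping only one edge at
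$u$ and one at $v$. Delete the other edges at $u$ and $v$, propose the edge $uv$, and undo these changes. The proposal is refused if it closes a cycle, and accepted if it joins two paths. So $u$ and $v$ are connected exactly when one of
the proposals is refused. \qed
\end{proof}

\end{document}
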